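# A DENSITY THEOREM FOR ALL IRREDUCIBLE REGULAR PREHOMOGENEOUS VECTOR SPACES

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $k$ be a number field and $(G,V)$ an irreducible regular prehomogeneous vector space over $k$, not necessarily split. A semi-stable rational orbit $x$ has a discriminant $\Delta(x)$. It also has an unnormalized Tamagawa number $\mu(x)$, the covolume of its connected stabilizer. A density theorem is an asymptotic formula for the sum of $\mu(x)$ over $\Delta(x)\le X$. If the stabilizer is finite, such a formula counts field extensions. If its identity component is a torus, it is a mean value theorem for class numbers times regulators. These formulas are the aim of the program of Wright and Yukie [21], and the motive for Yukie's study [22] of pairs of binary Hermitian forms.

We prove a density theorem for every such space over every number field. The main results are Theorems (5.3) and (6.2). Let $P$ be the relative invariant, $\kappa=\dim V/\deg P$, and $o(x)=[G_x(k):G_x^0(k)]$. The sum of $\mu(x)/o(x)$ behaves in one of three ways.

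1. If the generic stabilizer is disconnected, the sum over the orbits outside a thin set is $cX^\kappa+O(X^{\kappa-\delta})$. The constant is a product of local volumes, and infinitely many local conditions may be imposed.
2. If the generic stabilizer is connected and there are infinitely many orbits, the sum is asymptotic to $cX^\kappa(\log X)^{b-1}$, where $0<b<1$ is a rational Chebotarev density.
3. Otherwise there are only finitely many orbits.

Density theorems have so far been obtained one space at a time. Cubic fields were counted by Davenport–Heilbronn [7] and Datskovsky–Wright [6], and quartic and quintic fields by Bhargava [1] and Bhargava–Shankar–Wang [3]. Datskovsky [5] treated binary quadratic forms, Kable–Yukie [12] the space of [22], Taniguchi [19] inner forms of the $D_4$ case, and Hayasaka–Yukie [10] quadratic forms. For general spaces, Saito [15] wrote the zeta function as a usually infinite sum of Euler products. Finis and Lapid [9] proved convergence for $\mathrm{Re}(s)>\kappa$, and found the residue at $\kappa$ when there are no non-trivial special subspaces.

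Our proof needs neither the principal part of the zeta function nor a list of local orbits. It uses several earlier ideas.

- The subspaces in §§1,2 are special subspaces in the sense of [9], where a non-negativity statement like ours is the key step. Estimating theta series by the supports of rational points is due to Yukie.
- Removing a square factor of $P$ by a rational group element comes from [6], [7]. Combining this with Ekedahl's sieve, and enlarging the group for the purpose, comes from [2].
- The Euler products in §6 are a case of those in [15].

We do not optimize $\delta$, and we leave the local factors as volumes. The thin set cannot in general be dropped. It contains the orbits of infinite covolume responsible for the adjusting terms of [22], and the dihedral quartic fields.

In §1 we define the objects to be counted. In §2 we estimate the theta series. In §3 we study the orbit of codimension one; only there is the Sato–Kimura classification used. In §4 we bound the number of points where $P$ has a large square factor. The density theorems are proved in §§5,6.

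Put $m=[k:\mathbb Q]$. We write $\mathcal O$ for the integers of $k$ and $\mathbb A=k_\infty\times\mathbb A_f$ for the adeles. Unless stated otherwise, $v$ is a finite place, with prime $\mathfrak p_v$ and residue field $\mathbb F_v$ of order $q_v$. For $t>0$, $\underline t$ is the idele with components $t^{1/m}$ at the infinite places and $1$ elsewhere, so $|\underline t|=t$. We put $r_+=\max(r,0)$. The letter $\delta$ denotes a positive constant which may decrease from line to line.

## §1 Discriminants and Tamagawa numbers of rational orbits

Let $V$ be the affine space of dimension $n$, and $G\subset \mathrm{GL}(V)$ a connected $k$-subgroup acting absolutely irreducibly. We assume that $G$ has an open orbit $V^{\rm ss}$ whose complement $S$ is a hypersurface.

Then $G=\mathbb G_m\cdot G'$ with $G'$ semisimple, and $X^*(G)\cong\mathbb Z$. Hence $S$ is defined by one absolutely irreducible form $P$, of degree $d$, and $P(gx)=\chi(g)P(x)$. We take $P$ with coefficients in $\mathcal O$ and $P(1,0,\dots,0)\ne0$. With $\kappa=n/d$, the measure $|P|^{-\kappa}dy$ is invariant.

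Fix $x_0\in V^{\rm ss}(k)$. Its stabilizer $H$ is reductive. Since $\mathrm{Pic}\,V^{\rm ss}=0$, we have over $\bar k$

$$X^*(H)=X^*(G)/\mathbb Z\chi.\tag{1.1}$$

Let $e$ be the order of this group. Thus $\chi$ is the $e$-th power of a $k$-rational character.

Let $L_v=\mathcal O_v^n$, and let $K_v$ be its stabilizer in $G(k_v)$. We normalize $dy$ so that each $L_v$ and $V(\mathbb A)/V(k)$ have volume $1$. We fix a Haar measure $dg=dg_\infty\prod dg_v$ with $\mathrm{vol}(K_v)=1$. Let $G^1=\{g\in G(\mathbb A):|\chi(g)|=1\}$, with the quotient of $dg$ by $d^\times|\chi|$ as its measure. Put $\mathfrak V=\mathrm{vol}(G^1/G(k))$.

**Definition (1.2)** For $x\in V^{\rm ss}(k_v)$, let $\Delta_v(x)$ be the minimum of $|P|_v^{-1}$ on $G(k_v)x\cap L_v$. Let $M_v\subset L_v$ be the set of points attaining the minimum for their orbit. For $x\in V^{\rm ss}(k)$, put $\Delta(x)=\prod_v\Delta_v(x)$.

We choose the Haar measure on $G_x^0(k_v)$ for which

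$$\{g\in G(k_v)/G_x^0(k_v): gx\in M_v\}$$

has volume $1$. When $K_v$ is transitive on this set, this is the customary normalization, in which the integral connected stabilizer of a minimal point has volume $1$. By Lang's theorem this is so for almost all $v$. On $G_x^0(k_\infty)$ we choose the measure for which the quotient measure pushes forward to $|P|^{-\kappa}dy$. We define

$$\mu(x)=\mathrm{vol}(G_x^0(\mathbb A)/G_x^0(k)).$$

Next we define the thin set. Let $A$ be a maximal $k$-split torus of $G'$. Consider the pairs $(Q,U)$ in which $Q\supset A$ is a parabolic $k$-subgroup of $G$, $U$ is a $Q$-stable sum of $A$-weight spaces meeting $V^{\rm ss}$, and $\dim G/Q=\dim V/U$. There are finitely many such pairs.

Let $X_{Q,U}$ be the inverse image of $V^{\rm ss}$ under $G\times_QU\to V$. It is irreducible of dimension $n$, and each of its orbits maps onto $V^{\rm ss}$. So it is a single orbit, and a finite étale cover of $V^{\rm ss}$. Fix any finite extension $k'/k$ over which every $X_{Q,U}$ has a point above $x_0$. Over $k'$, each $X_{Q,U}$ is then a quotient of the cover $G/H^0\to V^{\rm ss}$.

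**Definition (1.3)** $V^{\rm gen}$ is the set of $x\in V^{\rm ss}(k)$ whose fiber in $G/H^0$ is irreducible over $k'$.

This set is $G(k)$-stable. For the space of [22], with $x_0$ split and $k'$ the quadratic field fixed there, the definition gives Yukie's set $L_0$.

The complement of $V^{\rm gen}$ is thin. Let $B(T)=\{x\in\mathcal O^n:\|x\|\le T^{1/m}\}$ for a fixed norm on $V(k_\infty)$. By Cohen's theorem [18, §3.4],

$$\#(B(T)\setminus V^{\rm gen})\ll T^{n-\delta}.\tag{1.4}$$

Let $\Phi=\Phi_\infty\otimes\bigotimes\Phi_v\ge0$ be a bounded measurable function of compact support on $V(\mathbb A)$, with $\Phi_\infty$ continuous. We put

$$\Theta(\Phi,t,g)=\sum_{x\in V^{\rm gen}}\Phi(\underline t^{-1}gx),\qquad I(\Phi,t)=\int_{G^1/G(k)}\Theta(\Phi,t,g)\,dg.$$

For a $G(k_\infty)$-orbit $\xi\subset V^{\rm ss}(k_\infty)$, let $\psi_\xi(r)$ be the integral of $\Phi_\infty$ over $\xi\cap\{|P|=r\}$, against the quotient of $|P|^{-\kappa}dy$ by $d^\times r$.

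Suppose that $x\in\xi\cap V^{\rm gen}$, and that $\prod|P|_v^{-1}$ has the constant value $N$ on the part of $G(\mathbb A_f)x$ where $\bigotimes\Phi_v\neq0$. By unfolding, the orbit of $x$ contributes

$$\frac{\mu(x)}{o(x)}\,\psi_\xi(Nt^{-d})\prod_v\frac{\int_{G(k_v)x}\Phi_v|P|_v^{-\kappa}dy}{\int_{G(k_v)x\cap M_v}|P|_v^{-\kappa}dy}\tag{1.5}$$

to $I(\Phi,t)$.

## §2 An estimate of the theta series

Let $\mathfrak a=X_*(A)\otimes\mathbb R$. For $a\in\mathfrak a$, let $\exp a\in A(k_\infty)$ be the element acting on the weight space $V_w$ by $\underline{\exp w(a)}$. In sums over the roots $\alpha$ and the weights $w$, we count multiplicities. Put $\rho(a)=\sum_\alpha\alpha(a)_+$.

By reduction theory there is a compact set $C\subset G^1$ such that $G^1=C\exp(\mathfrak a)G(k)$ and, for $f\ge0$,

$$\int_{G^1/G(k)}f(g)\,dg\ll\int_{\mathfrak a}\sup_{\omega\in C}f(\omega\exp a)\exp(-\rho(a))\,da.\tag{2.1}$$

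Given $a$, we write $V_{\le c}$ for the sum of the $V_w$ with $w(a)\le c$. We define $V_c$, $V_{>c}$, and the corresponding subspaces of $\mathfrak g=\mathrm{Lie}\,G$ similarly. Put

$$F(a,c)=\rho(a)-\sum_w(w(a)-c)_+.$$

**Lemma (2.2)** *If $c\ge0$ and $V_{\le c}$ meets $V^{\rm gen}$, then $F(a,c)\ge\delta\|a\|$.*

*Proof.* The pairs $(a,c)$ in question form a finite union of closed cones. The function $F$ is continuous and homogeneous, and equals $\rho(a)$ once $c\ge\max w(a)$. By compactness it is enough to show that $F(a,c)>0$ for $a\ne0$.

Let $x\in V_{\le c}\cap V^{\rm gen}$. We have $\mathfrak gx=V$ and $\mathfrak g_{\le s}x\subset V_{\le s+c}$. So

$$\dim\mathfrak g_{>s}\ge\dim V_{>s+c}\qquad(s\ge0).$$

Integration over $s$ gives $F(a,c)\ge0$. Suppose that $F(a,c)=0$. Then equality holds for every $s\ge0$.

Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak q=\mathfrak g_{\le0}$, and let $U=V_{\le c}$. The case $s=0$ shows that $(Q,U)$ is one of the pairs of §1. The fiber of $X_{Q,U}$ over $x$ is irreducible over $k'$ and contains the rational point $(1,x)$. Therefore $\pi:G\times_QU\to V$ is birational.

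For $u\in U$, let $J(u)$ be the determinant of the map $\mathfrak g/\mathfrak q\to V/U$, $Z\mapsto Zu$. Then $J(x)\neq 0$. Since $\dim\mathfrak g_s=\dim V_{s+c}$ for all $s>0$, this map is block triangular with square diagonal blocks. So $J$ depends only on the component of $u$ in $V_c$.

The inverse of $\pi$ gives an equivariant rational map

$$\phi:V\dashrightarrow G/Q\to\mathbb P(\wedge^l\mathfrak g),\qquad l=\dim\mathfrak g_{<0},$$

where the second map sends the base point to the line $\wedge^l\mathfrak g_{<0}$. Represent $\phi$ by a polynomial map $f:V\to\wedge^l\mathfrak g$ with coprime coordinates. This representative is unique up to a constant, so it is homogeneous and $G'$-equivariant.

On $U$ we have $f=f_0\cdot\varepsilon$, where $\varepsilon$ spans $\wedge^l\mathfrak g_{<0}$. By equivariance, the $a$-weights of the coordinates in any monomial of $f_0$ add up to $-\rho(a)<0$.

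If $J(u)\ne0$, the birational map $\pi$ is étale at $(1,u)$, hence a local isomorphism. Then $\phi$ is regular at $u$, and $f_0(u)\neq0$. Thus $f_0\ne0$, and each irreducible factor of $f_0$ divides $J$. It follows that $f_0$ involves only the coordinates of $V_c$. The weight of its monomials is then $c\deg f_0\ge0$, a contradiction.

Q.E.D.

**Proposition (2.3)** *For $t>0$, $\omega\in C$ and $a\in\mathfrak a$,*

$$\Theta(\Phi,t,\omega\exp a)\exp(-\rho(a))\ll t^n\exp(-\delta\|a\|).$$

*The constant depends only on a bound for $\Phi$ and on a compact set containing its support. In particular $I(\Phi,t)\ll t^n$.*

*Proof.* Since $|P(\underline t^{-1}gx)|=t^{-d}$, the series vanishes for small $t$. For the remaining $t$, put $c=\log t+c_1\ge0$, with $c_1$ a large constant.

The points which contribute lie in a fixed lattice, and $\|x_w\|^m\ll t\exp(-w(a))$ for each $w$. So they lie in $V_{\le c}$. As $\sum w(a)=0$, their number is

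$$\ll\prod_w\max(1,\exp(c-w(a)))\ll t^n\exp\Big(\sum_w(w(a)-c)_+\Big).$$

If there is any such point, Lemma (2.2) applies.

Q.E.D.

By (1.5), $\mu(x)$ is therefore finite for $x\in V^{\rm gen}$.

## §3 The orbit of codimension one

We say that a space has *property $(*)$* if the following two conditions hold.

- $S$ contains a dense orbit $S^0$.
- For every form of the space over a field $K$ of characteristic $0$, and every $y\in S^0(K)$, there is a $K$-rational cocharacter $\nu$ of $G_y$ with $\chi(\nu(s))=s^2$.

We use the table of the 29 reduced regular types in [17, §7]. In type (1) the group $H$ is connected. Types (16)–(19), (22), (25), (26) have a factor $\mathrm{Spin}(7)$, $\mathrm{Spin}(9)$, $\mathrm{Spin}(11)$ or $G_2$. Replacing this factor by $\mathrm{SO}(8)$, $\mathrm{SO}(16)$, $\mathrm{Spin}(12)$ or $\mathrm{SO}(7)$ respectively gives type (15) or (23), with the same $P$.

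The remaining types are *parabolic*. This means that there is a simple Lie algebra $\mathfrak G=\bigoplus\mathfrak G_{2i}$, graded by the eigenvalues of an element $h$, with the following properties: $\mathfrak G_{\ge0}$ is a maximal parabolic subalgebra, $V=\mathfrak G_2$, and $G$ is the centralizer of $h$ in the adjoint group. The algebras are as follows.

| $\mathfrak G$ | classical | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|
| type | 2, 3, 13, 15 | 4 | 8, 14 | 5, 12 | 6, 9, 10, 20, 23, 27 | 7, 11, 21, 24, 28, 29 |

Identify $V^*$ with $\mathfrak G_{-2}$ by the Killing form $\mathsf B$. On $\mathfrak g$ the linear forms $d\chi$ and $\mathsf B(h,\cdot)$ are proportional. So for a suitable constant $\gamma\ne0$, the elements $x$, $h$ and $x^*=\gamma\,dP_x/P(x)$ form an $\mathfrak{sl}_2$-triple for every $x\in V^{\rm ss}$.

**Lemma (3.1)** *A reduced space of parabolic type has property $(*)$ if $\chi=j\varpi$, with $j\ge2$ an integer and $\varpi$ an integral weight of $\mathfrak G$.*

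*Proof.* There are finitely many orbits [20], so $S^0$ exists. We first work over $\bar K$.

Take the irreducible $\mathfrak G$-module of highest weight $\varpi$, and put $N=\varpi(h)=2d/j$. The extreme eigenvalues of $h$ are $\pm N$, and their eigenspaces are lines, spanned by vectors $z_\pm$. The algebra $\mathfrak g$ acts on $z_-$ by $-\varpi$.

Write $x^Nz_-=R(x)z_+$. By $\mathfrak{sl}_2$-theory, the form $R$ has no zero on $V^{\rm ss}$. Its degree is $N\le d$. Hence $j=2$ and $R=cP$ with $c\neq0$. Applying $x^*$, we get

$$Nx^{N-1}z_-=c\gamma\,(dP_x)\,z_+.$$

This is a polynomial identity, so it holds at $y\in S^0$. There $dP_y\ne0$, and no non-zero element of $\mathfrak G_{-2}$ kills $z_+$. Thus $y^{N-1}z_-\ne0$, while $y^Nz_-=0$.

Complete $y$ to an $\mathfrak{sl}_2$-triple $(y,h_0,y^*)$ with $h_0\in\mathfrak g$ and $y^*\in\mathfrak G_{-2}$. Then $z_-$ is a lowest weight vector for this triple, so $\varpi(h_0)=N-1$. The element $h-h_0$ is the differential of a cocharacter $\nu$ of $G$. It kills $y$, and $\chi(h-h_0)=2$.

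It remains to choose $h_0$ over $K$. By Morozov's lemma we may take any solution of the linear conditions

$$h_0y=2y,\qquad h_0\in[y,\mathfrak G_{-2}]=\mathfrak g_y^\perp.$$

So it is enough that $\mathsf B|_{\mathfrak g}$ be defined over $K$. Now $\mathsf B(h,h)$ is rational, and on each simple factor of $\mathfrak g$ the form $\mathsf B$ is a rational multiple of the Killing form of that factor.

The Galois group can only permute isomorphic factors acting on tensor factors of $V$ of equal dimension. In the table these are the two factors $\mathrm{SL}(3)$ of type (12) and the factors $\mathrm{SL}(2)$ of $\mathrm{SO}(4)\times\mathrm{GL}(r)$. In both cases $\mathfrak G$ is simply laced, and the multiples agree.

Q.E.D.

**Lemma (3.2)** *A castling transformation which lowers the dimension preserves the generic stabilizer. If the smaller space has property $(*)$, so does the larger.*

*Proof.* Over $\bar K$ write $V=U\otimes E$ with $r=\dim E<\dim U<2r$. The group $G$ is generated by $\mathrm{GL}(E)$ and a semisimple group $G_1\subset\mathrm{GL}(U)$. Since $r\nmid\dim U$, the Galois group does not move the factor $\mathrm{SL}(E)$. So $G_1$, $\mathrm{End}(E)$ and $\mathcal A=\mathrm{End}(U)$ are defined over $K$ inside $\mathrm{End}(V)$.

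Let $y\in V(K)$ be injective as a map $E^*\to U$, with image $W$. The right ideal

$$\mathrm{Hom}(U,W)=\{z\in\mathcal A:zV\subset\mathrm{End}(E)y\}$$

is defined over $K$. Put $V^\flat=\mathcal A/\mathrm{Hom}(U,W)=\mathrm{Hom}(U,U/W)$, and let $y^\flat$ be the class of $1$. Let $G^\flat$ be generated by $G_1$ and $\mathrm{Aut}_{\mathcal A}(V^\flat)=\mathrm{GL}(U/W)$. This is a $K$-form of the castling transform.

The injective elements of $V$ and the surjective elements of $V^\flat$ have complements of codimension at least two. They are principal bundles over the same Grassmannian. So the open orbits correspond, as do the singular hypersurfaces and their dense orbits.

Both $G_y$ and $G^\flat_{y^\flat}$ are $K$-isomorphic to the stabilizer of $W$ in $G/\mathrm{GL}(E)$. For $y\in S^0$, the restriction of $\chi$ to $G_y$ is the character on the normal line to $S$, which can be read on the Grassmannian.

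Q.E.D.

**Proposition (3.3)** *Suppose that $H$ is disconnected. Then $e\ge2$. Moreover, there is a connected $k$-group $G^+$ with $G\subset G^+\subset\mathrm{GL}(V)$, such that $P$ is a relative invariant of $G^+$ and $(G^+,V)$ has property $(*)$.*

*Proof.* By Lemma (3.2) the reduced type is not (1). If it is parabolic, take $G^+=G$. Otherwise enlarge one factor as described above. That factor is the only one not of type A, and it is untouched by castling. The larger factor is the connected stabilizer of its invariant quadratic or quartic form. So $G^+$ is defined over $k$.

Let $H^+$ be the stabilizer of $x_0$ in $G^+$. By Lemma (3.2) it is geometrically the centralizer of an $\mathfrak{sl}_2$-triple in a simple adjoint group. Thus $\pi_0(H^+)$ is an elementary abelian $2$-group or one of $\mathfrak S_3,\mathfrak S_4,\mathfrak S_5$ (see [4]).

The group $\pi_1(V^{\rm ss}(\mathbb C))$ is an extension of $\pi_0(H^+)$ by an abelian group, so it has no non-trivial perfect quotient. It maps onto $\pi_0(H)\neq1$. Hence $H$ has a non-trivial character, and $e\ge2$ by (1.1).

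If $G^+=G$, this verifies the hypothesis of Lemma (3.1) for the reduced space. In types (15) and (23) the hypothesis always holds: $\chi$ is the square of the determinant of the general linear factor in the first, and twice the highest root in the second. Now apply Lemma (3.2).

Q.E.D.

## §4 Square factors of the relative invariant

**Proposition (4.1)** *Suppose that $H$ is disconnected. For $M,T\ge1$,*

$$\#\{x\in B(T):\mathrm{ord}_vP(x)\ge2\text{ for some }v\text{ with }q_v>M\}\ll T^nM^{-\delta}+T^{n-\delta}.$$

The statement involves only $P$. So in this section we replace $G$ by $G^+$, and assume property $(*)$.

Apply $(*)$ to the generic point $y$ of $S$. The linear form $dP_y$ has weight $2$ under $\nu$, so there is a vector $z$ of weight $2$ with $dP_y(z)=1$. Then

$$\nu(s)(y+uz)=y+s^2uz,\qquad P(y+uz)=u,\qquad \mathfrak gy+\langle z\rangle=V.\tag{4.2}$$

We spread these data out. There is a polynomial $R$ over $\mathcal O$, prime to $P$, with the following property for almost all $v$. If $y\in L_v$, $P(y)=0$ and $R(y)$ is a unit, then $\nu$ and $z$ exist over $\mathcal O_v$ and satisfy (4.2) over $\mathcal O_v$. We may also assume that $S$ is smooth modulo $\mathfrak p_v$ away from $R=0$. For $j\ge1$, put

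$$W_j=K_v\cdot\{x\in L_v:R(x)\in\mathcal O_v^\times,\ \mathrm{ord}_vP(x)=j\}.$$

**Lemma (4.3)** *For almost all $v$, all $j\ge2$ and all $G(k_v)$-orbits $\zeta$,*

$$\mathrm{vol}(\zeta\cap W_j)\ll q_v^{-2}\,\mathrm{vol}\{x\in\zeta\cap L_v:\mathrm{ord}_vP(x)=j-2\},$$

*with a constant independent of $v$, $j$ and $\zeta$.*

*Proof.* Write $q=q_v$, which we take odd, and let $\pi$ be a uniformizer. Clearly $\mathrm{vol}(W_j)\ll q^{-j}$.

Let $x\in W_i$ with $i\ge1$ and $R(x)$ a unit. Lift its reduction to a zero $y$ of $P$. By (4.2) and Hensel's lemma, every point congruent to $y$ has the form $g(y+uz)$ with $g\equiv1$ and $u\equiv0$. Elements of $1+\mathfrak p_v$ are squares. So $K_vx$ contains all $x'\equiv x$ with $P(x')/P(x)\equiv1$, and these form a set of volume $q^{-n-i}$.

Such sets are indexed by the reduction of $(x,\pi^{-i}P(x))$, a point of $S\times\mathbb G_m$ over $\mathbb F_v$. The geometric orbit of this point has dimension $n$. Its $G(\mathbb F_v)$-orbit therefore has $\gg q^n$ elements, since the stabilizers have bounded degree. Hence $\mathrm{vol}(K_vx)\gg q^{-i}$. The same count in $V^{\rm ss}(\mathbb F_v)$ gives $\mathrm{vol}(K_vx)\gg1$ when $P(x)$ is a unit.

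If $\zeta$ meets $W_j$, it contains a point $y+uz$ with $\mathrm{ord}_vu=j$. Applying $\nu(\pi^{-1})$ gives the point $y+\pi^{-2}uz$ of $\zeta\cap L_v$. Its $K_v$-orbit has volume $\gg q^{2-j}$.

Q.E.D.

*Proof of Proposition (4.1).* We may assume that $M$ is large. Choose $\Phi_\infty\geq 1$ on a neighborhood of the unit ball. For $Z\subset L_v$, let $\Phi^Z$ have the factor $\Phi_\infty$, the characteristic function of $Z$ at $v$, and that of the lattice at every other finite place.

Split the other factors according to the value of $|P|$, and compare the contributions (1.5) by Lemma (4.3). With Proposition (2.3), we get

$$\sum_{j\ge2}I(\Phi^{W_j},T)\ll q_v^{2\kappa-2}\,I(\Phi^{L_v},Tq_v^{-2/d})\ll q_v^{-2}T^n.$$

For $g$ in a fixed neighborhood of $1$, the series $\Theta(\Phi^{W_j},T,g)$ is at least $\#(B(T)\cap V^{\rm gen}\cap W_j)$. We sum over $q_v>M$. This bounds by $O(T^n/M)$ the number of points of $V^{\rm gen}$ for which $R(x)$ is a unit at the place in question. The points outside $V^{\rm gen}$ are bounded by (1.4).

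For the remaining points, a rational prime $p>M^{1/m}$ divides both $\mathrm N_{k/\mathbb Q}P(x)$ and $\mathrm N_{k/\mathbb Q}R(x)$. These are coprime polynomials in $mn$ integer variables. We use the geometric sieve [2, §3.2]: in a box of side $r$ in $\mathbb Z^l$, two fixed coprime polynomials have a common prime factor greater than $Y$ at $O(r^l/Y+r^{l-1})$ points. This gives $O(T^nM^{-1/m}+T^{n-1/m})$.

Q.E.D.

## §5 The density theorem I

In this section $H$ is disconnected, and $G$ is again the given group. We call a function $w=\prod w_v$ on $V(\mathbb A_f)$ *admissible* if it satisfies the following conditions.

- Each $w_v$ is measurable, has values in $[0,1]$, has compact support, and is invariant under an open subgroup of $G(k_v)$.
- For almost all $v$, $w_v$ is $K_v$-invariant, is supported on $L_v$, and equals $1$ at the points of $L_v$ with $\mathrm{ord}_vP\le1$.

**Lemma (5.1)** *Let $w$ be admissible and $\Lambda,T\ge1$. Let $\varphi$ be a function on $V(k_\infty)$ with $|\varphi|\le1$, supported in $\|x\|\le T^{1/m}$, with Lipschitz constant at most $\Lambda T^{-1/m}$. Then*

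$$\sum_{x\in V^{\rm gen}}w(x)\varphi(x)=\int w\int\varphi+O(\Lambda T^{n-\delta}).$$

*Proof.* After scaling we may assume that $w$ is supported on $\prod L_v$. Let $\mathfrak c$ be the product of the primes at which the second condition fails. Put $M=T^\eta$, with $\eta>0$ small.

By (1.4) and Proposition (4.1), we may sum over all of $\mathcal O^n\cap V^{\rm ss}$ and replace $w$ by $w^M=\prod_{q_v\le M}w_v$.

Let $\sigma(\mathfrak m)$ be the density of the condition $\mathfrak m\mid P(x)$. We have

$$\sigma(\mathfrak p_v^j)\ll\min(q_v^{-2},q_v^{-j/d})\qquad(j\ge2).\tag{5.2}$$

The first bound holds because $S$ is reduced. The second follows by regarding $P$ as a polynomial of degree $d$ in the first variable.

Thus the mean of $w^M$ on $\prod L_v$ is $\int w+O(1/M)$. Also $\sum\sigma(\mathfrak m)(\mathrm N\mathfrak m)^\delta$ converges, where $\mathfrak m$ runs over the ideals which are square-full away from $\mathfrak c$.

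For such $\mathfrak m$, composed of primes of norm at most $M$, put

$$u_{\mathfrak m}=\prod_{v\mid\mathfrak c}w_v\prod_{v\mid\mathfrak m,\ v\nmid\mathfrak c}(w_v-1)$$

at the points where $\mathrm{ord}_vP=\mathrm{ord}_v\mathfrak m$ for all $v\mid\mathfrak{cm}$. Put $u_{\mathfrak m}=0$ elsewhere. Then $w^M=\sum u_{\mathfrak m}$ away from $P=0$.

By the Nullstellensatz, a power of $P(x)$ lies in the ideal of maximal minors of the map $\mathfrak g\to V$, $Z\mapsto Zx$. So by Hensel's lemma, $u_{\mathfrak m}$ is periodic modulo $\mathfrak c'\mathfrak m^{C_1}$, for a fixed ideal $\mathfrak c'$ and a constant $C_1$. Counting in residue classes, the terms with $\mathrm N\mathfrak m\le M$ give their integrals, with total error $O(\Lambda M^{C_2}T^{n-1/m})$.

For each $x$, only $O(T^\epsilon)$ of the $u_{\mathfrak m}(x)$ are non-zero. If one with $\mathrm N\mathfrak m>M$ is non-zero, then $P(x)$ is divisible by an ideal of the same kind with norm in $(M,M^3]$. So these terms contribute

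$$O\big(T^{n+\epsilon}M^{-\delta}+M^{C_2}T^{n+\epsilon-1/m}\big).$$

Their integrals contribute $O(T^nM^{-\delta})$. We choose first $\eta$ and then $\epsilon$ small.

Q.E.D.

**Theorem (5.3)** *Suppose that the generic stabilizer is disconnected. Let $\xi$ be a $G(k_\infty)$-orbit in $V^{\rm ss}(k_\infty)$. For each $v$ let $\Sigma_v$ be a non-empty union of orbits in $V^{\rm ss}(k_v)$. Assume that, for almost all $v$, $\Sigma_v$ contains every orbit with $\Delta_v\le q_v$. Then there is $\delta>0$ such that*

$$\sum_{\substack{x\in G(k)\backslash V^{\rm gen},\ \Delta(x)\le X\\ x\in\xi,\ x\in\Sigma_v\text{ for all }v}}\frac{\mu(x)}{o(x)}=\frac{\mathfrak V}{\kappa}\prod_v\mathrm{vol}(M_v\cap\Sigma_v)\,X^\kappa+O(X^{\kappa-\delta}).$$

*The product converges absolutely and is positive.*

*Proof.* Let $w_v$ be the characteristic function of $M_v\cap\Sigma_v$. On an orbit, $\mathrm{ord}_vP$ is constant modulo $e$, and $e\ge2$. So the points of $L_v$ with $\mathrm{ord}_vP\le1$ are minimal, and $w$ is admissible. The last assertion follows from (5.2).

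Let $\Phi=\Phi_\infty\otimes w$, where $\Phi_\infty$ is bounded, is supported in a fixed compact set, and has Lipschitz constant $O(\Lambda)$.

First let $g\in C\exp a$ with $\|a\|\le\eta\log t$. The functions $w(g_f\,\cdot)$ are admissible and finite in number. We apply Lemma (5.1) to $\Phi_\infty(\underline t^{-1}g_\infty\,\cdot)$, with $T=t^{1+O(\eta)}$ and with $\Lambda t^{O(\eta)}$ in place of $\Lambda$. Since $|\det g|=1$, we get for small $\eta$

$$\Theta(\Phi,t,g)=t^n\int\Phi+O(\Lambda t^{n-\delta}).$$

By (2.1) and Proposition (2.3), the rest of $G^1/G(k)$ has volume $O(t^{-\delta})$ and contributes $O(t^{n-\delta})$ to $I(\Phi,t)$. Therefore

$$I(\Phi,t)=\mathfrak V\,t^n\int\Phi+O(\Lambda t^{n-\delta}).$$

Let $0\le\psi\le1$ be supported in $[1/4,2]$, with Lipschitz constant $\Lambda$. Take

$$\Phi_\infty(y)=\psi(|P(y)|)\,\varphi_0\big(|P(y)|^{-1/(md)}y\big),$$

where $\varphi_0\ge0$ is a fixed smooth function of compact support and total mass $1$ on $\xi\cap\{|P|=1\}$. Then $\psi_\xi=\psi$. With $X=t^d$, formula (1.5) gives

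$$\sum_x\frac{\mu(x)}{o(x)}\psi\Big(\frac{\Delta(x)}X\Big)=\mathfrak VX^\kappa\int w\int_0^\infty\psi(r)r^\kappa d^\times r+O(\Lambda X^{\kappa-\delta}).$$

Here $x$ runs over the generic orbits satisfying the local conditions.

We approximate the characteristic function of $(1/2,1]$ from above and below, with $\Lambda=X^{\delta/2}$. Summing the result over $X,X/2,X/4,\dots$ proves the theorem.

Q.E.D.

## §6 The density theorem II

In this section $H$ is connected, so $V^{\rm gen}=V^{\rm ss}(k)$ and $o(x)=1$. By (1.1), $H$ is semisimple.

Let $Z$ be the kernel of the simply connected cover of $H$, and put $\Pi=\mathrm{Hom}_k(Z,\mathbb G_m)$. The $H$-torsor $G\to V^{\rm ss}$ defines a class $\beta\in H^2(V^{\rm ss},Z)$ with $\beta(x_0)=0$. Its residue lies in $H^1(S^{\rm sm},Z(-1))$, where $S^{\rm sm}$ is the smooth locus.

Choose a connected Galois étale cover of $S^{\rm sm}$, with group $\Gamma$, which splits both $Z(-1)$ and the residue. Represent the residue by a cocycle $\theta:\Gamma\to Z(-1)$.

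**Definition (6.1)** Put $\Gamma^*=\{\gamma\in\Gamma:\theta(\gamma)\notin(\gamma-1)Z(-1)\}$ and $b=|\Gamma^*|/|\Gamma|$.

Since $1\notin\Gamma^*$, we have $b<1$.

**Theorem (6.2)** *Suppose that the generic stabilizer is connected. If $b=0$, then $G(k)\backslash V^{\rm ss}(k)$ is finite. If $b>0$, there is $c>0$ such that, for every $G(k_\infty)$-orbit $\xi\subset V^{\rm ss}(k_\infty)$,*

$$\sum_{\substack{x\in G(k)\backslash V^{\rm ss}(k)\\ x\in\xi,\ \Delta(x)\le X}}\mu(x)\sim cX^\kappa(\log X)^{b-1}.$$

*Proof.* For $p\in\Pi$ and any place $v$, put $\eta_{p,v}(y)=\exp(2\pi\sqrt{-1}\,\mathrm{inv}_v\,p(\beta(y)))$. We use the following facts from [13], [14], [16].

(a) For finite $v$, the map $H^1(k_v,H)\to H^2(k_v,Z)$ is bijective. So $\beta(y)$ determines the orbit of $y$.

(b) A family of local classes for $H$, almost all trivial, is global if and only if its invariants have sum zero for every $p\in\Pi$.

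(c) Let $\ker^1(H)$ be the set of locally trivial classes in $H^1(k,H)$. Its order is the same for all inner forms of $H$, and their Tamagawa number is $|\Pi|/|\ker^1(H)|$.

(d) Adjoint groups satisfy the Hasse principle.

The center of $G$ is $\mathbb G_m$, so $G$ satisfies the Hasse principle by (d) and Hilbert 90. Hence a family of local orbits satisfying the condition in (b) comes from exactly $|\ker^1(H)|$ rational orbits, and other families come from none.

Since $\det$ is trivial on $H$, $\kappa$ is an integer. Dividing a gauge form of $G$ by $P^{-\kappa}dy$ gives a gauge form on each $G_x$. For almost all $v$, the points of $L_v$ where $P$ is a unit form one $K_v$-orbit, by Lang's theorem. Let $\lambda_v$ be its volume, and put $\lambda_v=1$ at the other places. Comparing the measure of §1 with the Tamagawa measure and using (c), we get

$$\mu(x)=c_1\prod_v\lambda_v^{-1}\int_{G(k_v)x\cap M_v}|P|_v^{-\kappa}dy,$$

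where $c_1>0$ does not depend on $x$. By orthogonality of characters,

$$\sum_{x\in\xi}\frac{\mu(x)}{\Delta(x)^s}=c_2\sum_{p\in\Pi}\eta_{p,\infty}(\xi)D_p(s),\qquad D_p(s)=\prod_v\lambda_v^{-1}\int_{M_v}\eta_{p,v}|P|_v^{s-\kappa}dy,\tag{6.3}$$

with $c_2>0$. Each local factor is entire, since there are finitely many local orbits.

We compute the factors for almost all $v$. Let $y\in L_v$ have $\mathrm{ord}_vP(y)=1$ and reduction $\bar y\in S^{\rm sm}(\mathbb F_v)$. Let $\gamma\in\Gamma$ be a Frobenius element at $\bar y$.

The section $y$ meets $S$ transversally. So under the isomorphism $H^2(k_v,Z)\cong H^1(\mathbb F_v,Z(-1))$, the class $\beta(y)$ becomes that of $\theta(\gamma)$. By (a), $y$ is minimal exactly when $\beta(y)\ne0$, that is, when $\gamma\in\Gamma^*$. Moreover $\eta_{p,v}(y)=\theta_p(\gamma)$, where $\theta_p$ is the character of $\Gamma$ obtained from $\theta$ and $p$.

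Let $k_1$ be the field of constants of the cover. Let $A_p(v)$ be the average of $1_{\Gamma^*}\theta_p$ over the elements of $\Gamma$ above the Frobenius class of $v$ in $\mathrm{Gal}(k_1/k)$. By the Lang–Weil estimate and (5.2), the local factor is

$$1+A_p(v)q_v^{\kappa-1-s}+O(q_v^{-5/4})\qquad(\mathrm{Re}(s)\ge\kappa-\delta).$$

The Artin $L$-functions of $k_1/k$ have no zeros or poles on the closed half plane $\mathrm{Re}(s)\ge1$, apart from the pole at $1$ for the trivial character. Therefore

$$D_p(s)=(s-\kappa)^{-b_p}g_p(s),\qquad b_p=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma^*}\theta_p(\gamma),$$

where $g_p$ is holomorphic for $\mathrm{Re}(s)\ge\kappa$ and $g_0(\kappa)>0$.

Suppose that $b>0$. Note that $\theta_p=1$ outside $\Gamma^*$. So either $\mathrm{Re}(b_p)<b$, or $\theta_p$ is trivial. In the second case the Brauer class $p(\beta)$ extends to $V$ by purity. It is then constant, and it vanishes at $x_0$. Such $p$ give the same term in (6.3) as $p=0$.

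Delange's Tauberian theorem [8] applies to a Dirichlet series with non-negative coefficients which equals $g(s)(s-\kappa)^{-b}$ plus finitely many terms of the same form with exponents of smaller real part. The factors must be holomorphic for $\mathrm{Re}(s)\ge\kappa$, with $g(\kappa)\ne0$. The summatory function is then asymptotic to a positive multiple of $X^\kappa(\log X)^{b-1}$. This proves the second assertion.

Suppose that $b=0$. The geometric subgroup of $\Gamma$ acts trivially on $Z(-1)$, so $\theta$ vanishes on it. Hence $\theta$ comes from a class in $H^1(k,Z(-1))$, which is trivial at almost all places because $\Gamma^*$ is empty.

The cup product of this class with $P$, with a suitable sign, has the same residue as $\beta$. By purity the difference comes from $H^2(k,Z)$. Thus $\beta$ vanishes on $V^{\rm ss}(k_v)$ for almost all $v$, and there is only one orbit at these places. So there are finitely many rational orbits.

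Q.E.D.

**Remark (6.4)** We have $e=d/|G'\cap\mathbb G_m|$. By (1.1) and Proposition (3.3), Theorem (5.3) applies exactly when this number exceeds $1$. Some examples follow.

- For the spaces of cubic, quartic and quintic algebras, $\kappa=1$.
- For all forms of the $D_4$ case, including that of [22], $\kappa=2$. For the pairs of ternary Hermitian forms of [11], $\kappa=3/2$. In these cases $G_x^0$ is a torus, and $\mu(x)$ is its class number times its regulator, up to local factors and roots of unity.
- Theorem (5.3) covers all forms of $\wedge^3k^8$, of pairs of exceptional Jordan algebras, of the half-spin representation of $\mathrm{Spin}(14)$, and of the $56$-dimensional representation of $E_7$. Here $\kappa=7/2$, $9/2$, $8$, $14$ respectively.
- For quadratic forms in an odd number $r\ge3$ of variables, $H=\mathrm{SO}(r)$ and $b=1/2$. Theorem (6.2) gives $cX^{(r+1)/2}(\log X)^{-1/2}$.

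## References

[1] M. Bhargava, The density of discriminants of quartic rings and fields, Ann. of Math. 162 (2005); The density of discriminants of quintic rings and fields, ibid. 172 (2010).

[2] M. Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.

[3] M. Bhargava, A. Shankar and X. Wang, Geometry-of-numbers methods over global fields I, arXiv:1512.03035.

[4] D. Collingwood and W. McGovern, *Nilpotent orbits in semisimple Lie algebras*, Van Nostrand Reinhold, 1993.

[5] B. Datskovsky, A mean value theorem for class numbers of quadratic extensions, Contemp. Math. 143 (1993).

[6] B. Datskovsky and D. J. Wright, Density of discriminants of cubic extensions, J. reine angew. Math. 386 (1988).

[7] H. Davenport and H. Heilbronn, On the density of discriminants of cubic fields II, Proc. Roy. Soc. London A 322 (1971).

[8] H. Delange, Généralisation du théorème de Ikehara, Ann. Sci. École Norm. Sup. 71 (1954).

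[9] T. Finis and E. Lapid, On the convergence of zeta functions of prehomogeneous vector spaces, arXiv:2405.04153.

[10] N. Hayasaka and A. Yukie, On the density of unnormalized Tamagawa numbers of orthogonal groups I, Publ. RIMS 44 (2008).

[11] A. C. Kable and A. Yukie, Prehomogeneous vector spaces and field extensions II, Invent. Math. 130 (1997).

[12] A. C. Kable and A. Yukie, The mean value of the product of class numbers of paired quadratic fields I, II, arXiv:math/9906174, math/9906175.

[13] R. Kottwitz, Stable trace formula: elliptic singular terms, Math. Ann. 275 (1986); Tamagawa numbers, Ann. of Math. 127 (1988).

[14] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

[15] H. Saito, Explicit form of the zeta functions of prehomogeneous vector spaces, Math. Ann. 315 (1999); Convergence of the zeta functions of prehomogeneous vector spaces, Nagoya Math. J. 170 (2003).

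[16] J.-J. Sansuc, Groupe de Brauer et arithmétique des groupes algébriques linéaires sur un corps de nombres, J. reine angew. Math. 327 (1981).

[17] M. Sato and T. Kimura, A classification of irreducible prehomogeneous vector spaces and their relative invariants, Nagoya Math. J. 65 (1977).

[18] J.-P. Serre, *Topics in Galois theory*, Jones and Bartlett, 1992.

[19] T. Taniguchi, A mean value theorem for the square of class number times regulator of quadratic extensions, arXiv:math/0410531.

[20] E. B. Vinberg, The Weyl group of a graded Lie algebra, Izv. Akad. Nauk SSSR 40 (1976).

[21] D. J. Wright and A. Yukie, Prehomogeneous vector spaces and field extensions, Invent. Math. 110 (1992).

[22] A. Yukie, On the Shintani zeta function for the space of pairs of binary Hermitian forms, arXiv preprint, 1996.
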